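\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\numberwithin{equation}{section}

\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\X}{\mathscr{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\Avg}{\mathop{\mathbb{E}}}

\begin{document}

\title[Zeros of $L$-functions in positive characteristic]{On the zeros of twisted automorphic $L$-functions \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Asai, exterior square, symmetric square and Rankin-Selberg $L$-functions over a global function field are known to be rational, to satisfy a functional equation, and to have their zeros on the critical line. We prove a non-vanishing theorem on that line. Fix a cuspidal representation, a point $s_0$, and a power $\ell^a$ of an odd prime other than the characteristic. Then the twisted $L$-function is non-zero at $s_0$ for $100\%$ of the characters of order dividing $\ell^a$. The function field is fixed and arbitrary, characteristic $2$ included, and there is no hypothesis on rank, ramification or monodromy. The result holds for the $L$-function of every semisimple $\ell$-adic Galois representation.
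\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a global function field with field of constants $\mathbb{F}_q$. Let ${\bf M}$ be a Siegel Levi subgroup of a split classical group or of a quasi-split unitary group, or a maximal Levi subgroup of a general linear group. The Langlands-Shahidi method attaches $L$-functions $L(s,\pi,r_i)$ to a cuspidal automorphic representation $\pi$ of ${\bf M}(\mathbb{A}_k)$. They are the standard, Rankin-Selberg, exterior square, symmetric square and Asai $L$-functions. Lomel\'i proved that they are rational and satisfy a functional equation \cite[Theorem~7.7]{lom}, and later extended this to all Langlands-Shahidi $L$-functions \cite{lomLS,lomrat}. For the groups ${\bf M}$ above, the theorems of Deligne and L.~Lafforgue \cite{del,laf} put the zeros on the critical line.

None of this says whether an $L$-function vanishes at a given point of that line, for instance at the centre. We answer this question for almost all twists of $\pi$. Fix an odd prime $\ell \nmid q$ and an integer $a \geq 1$. Let $\X$ be the group of characters $\chi$ of $k^\times \backslash \mathbb{A}_k^\times$ with $\chi^{\ell^a} = 1$, and let $\X(c)$ be the finite set of those whose conductor has degree at most $c$. Write $\pi_\chi = \pi \otimes (\chi \circ \det)$, as in \S~7.1. Our main result is part (iv) of the following theorem (see Theorem~7.3).

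\medskip

\noindent {\bf Theorem.} \emph{Let $\pi$ be a unitary cuspidal automorphic representation of ${\bf M}(\mathbb{A}_k)$. For each $i$, the $L$-functions $L(s,\pi_\chi,r_i)$, $\chi \in \X$, have the following properties.}
\begin{itemize}
   \item[(i)] (Rationality) \emph{They are rational in $q^{-s}$, and all but finitely many are polynomials.}
   \item[(ii)] (Functional equation) $L(s,\pi_\chi,r_i) = \varepsilon(s,\pi_\chi,r_i) L(1-s,\tilde{\pi}_\chi,r_i)$, \emph{where $\tilde{\pi}_\chi$ is the contragredient of $\pi_\chi$.}
   \item[(iii)] (Riemann hypothesis) \emph{Their zeros lie on the line $\Re(s) = 1/2$.}
   \item[(iv)] (Non-vanishing) \emph{For every $s_0 \in \mathbb{C}$,}
   \begin{equation*}
      \lim_{c \to \infty} \frac{\# \{ \chi \in \X(c) \mid L(s_0,\pi_\chi,r_i) \neq 0 \}}{\# \X(c)} = 1 .
   \end{equation*}
\end{itemize}

\medskip

\noindent{\bf Remark.} \emph{Parts {\rm (i)--(iii)} are known, and the case $\chi = 1$ of {\rm (i)} and {\rm (ii)} is Lomel\'i's theorem. In {\rm (iv)}, density one cannot be improved to ``all but finitely many'', already for cubic Dirichlet $L$-functions \cite{dl}.}

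\medskip

We prove (iv) for the $L$-function of any semisimple $\ell$-adic representation of the Galois group of $k$ (Theorem~7.2). It therefore applies to V.~Lafforgue's parameter \cite{vlaf} of a cuspidal representation of any connected reductive group, composed with any representation of the $L$-group.

Several kinds of non-vanishing theorems were known. Monodromy and homological stability give proportions that approach the expected one as $q$ grows \cite{katz,els}. For a fixed field, moments give a positive proportion for Dirichlet $L$-functions of fixed order \cite{dfl1,dfl2}. Over number fields, congruences produce many non-vanishing twists of fixed order \cite{mr,kn}. Density one statements come from Smith's work on Selmer groups in twist families \cite{smith}; see also \cite{kp}. The analogue of (iv) for central values of quadratic Dirichlet $L$-functions over function fields is the subject of the recent papers \cite{kps,chowla}. For $L$-functions of arbitrary degree over an arbitrary fixed function field, we know of no earlier result giving even a positive proportion.

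The strategy we follow is Smith's. One arranges the twists in grids, and one studies higher Cassels-Tate pairings through their alternating sums over cubes, which are governed by Frobenius elements in nilpotent extensions. Smith determines the distribution of the Selmer groups, under hypotheses on the Galois module. We do not determine any distribution, and this is how we avoid all such hypotheses. We show only that each pairing is invariant in law under one explicit translation. We then choose the lattice in terms of the cohomology classes to be excluded, so that this translation detects them.

One expects (iv) for characters of every order greater than $2$, and for quadratic characters once forced zeros are taken into account. We do not prove this. The oddness of $\ell$ is used in \S~6.1. That the order is a prime power is used in \S~3.1, where a composite order would require a strong bound for $\ell$-torsion in class groups.

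The article is arranged as follows. In \S~1 a zero is converted into a pair of Galois cohomology classes. In \S~2 the family $\X(c)$ is cut into grids. In \S~3 we show that cocycles modulo $(\zeta_\ell - 1)^m$ depend in a simple way on the point of an $m$-dimensional grid. The pairing between such cocycles is defined in \S~4, where its alternating sum over a cube is computed. In \S~5 we deduce that a pair of cocycles lifts further with probability at most about $1/\ell$. This is iterated in \S~6, and the results on $L$-functions are collected in \S~7.

\section{Zeros and Galois cohomology}

\subsection{Notation} Let $\mathscr{C}$ be the smooth projective curve with function field $k$. Let $\Gamma = \Gal(k^s/k)$, and let $\Gamma_S$ be its largest quotient unramified outside a set of places $S$. For each place $v$ put $q_v = q^{\deg v}$. The choice of a prime of $k^s$ above $v$ gives inertia and decomposition groups $I_v \subset \Gamma_v$ and a geometric Frobenius element $\varphi_v$. We fix an isomorphism $\Qlb \simeq \mathbb{C}$ and view $\X$ as a group of characters of $\Gamma$. These characters are tamely ramified. Densities in $\X$ refer to the sets $\X(c)$, $c \to \infty$.

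All $\ell$-adic representations are continuous and unramified almost everywhere. For such a representation $\rho$, put
\begin{equation*}
   L(Z,\rho) = \prod_v \det(1 - Z^{\deg v} \varphi_v \mid \rho^{I_v})^{-1}.
\end{equation*}
Cochains are continuous and inhomogeneous, with differential $\partial$. Thus $\partial t(g) = gt - t$, and $(f \cup f')(g,h) = f(g) \otimes g f'(h)$ for $1$-cochains $f$, $f'$.

Let $E$ be a finite extension of $\mathbb{Q}_\ell$ containing the $\ell^a$-th roots of unity, with ring of integers $\OO$ and uniformizer $\varpi$. Fix $\zeta \in \OO$ of order $\ell$, and put
\begin{equation*}
   \lambda = \zeta - 1, \qquad \Lambda = \OO / \lambda \OO .
\end{equation*}
The ring $\Lambda$ is an $\mathbb{F}_\ell$-algebra. For a representation $V$ over $E$ and a stable lattice $T \subset V$, put $V^* = {\rm Hom}(V,E(1))$ and $T^* = {\rm Hom}(T,\OO(1))$. We call $V$ \emph{locally acyclic} if no open subgroup of a decomposition group fixes a non-zero vector of $V$ or of $V^*$.

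Let $S_0$ be a finite non-empty set of places outside which $V$ is unramified. Let $S(\chi)$ be the union of $S_0$ and the set of places where $\chi$ ramifies. We call $\chi \in \X$ \emph{exceptional} if
\begin{equation} \label{exceptional}
   H^1(\Gamma_{S(\chi)}, V \otimes \chi) \neq 0 \quad \text{and} \quad H^1(\Gamma_{S(\chi)}, V^* \otimes \chi^{-1}) \neq 0 .
\end{equation}
An exceptional character remains so when $S_0$ is enlarged.

\subsection{Lemma} \emph{Let $\rho$ be an irreducible representation of $\Gamma$ over $\Qlb$, and let $Z_0 \in \Qlb^\times$. Consider the $\chi \in \X$ that ramify at some place where $\rho$ does not. For these, $L(Z,\rho \otimes \chi)$ is a polynomial. Either none of these polynomials vanishes at $Z_0$, or there is an irreducible locally acyclic $V$ such that $L(Z_0,\rho \otimes \chi) = 0$ only for exceptional $\chi$.}

\medskip

\noindent\emph{Proof.} Twisting $\rho$ by a character of $\Gal(\overline{\mathbb{F}}_q/\mathbb{F}_q)$ rescales $Z$. We may therefore assume that $\det \rho$ has finite order \cite[1.3.4]{del}. Then $\rho$ is pure of weight $0$ \cite[Th\'eor\`eme~VII.6]{laf}. Neither $\rho \otimes \chi$ nor its dual has geometric invariants, so
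\begin{equation*}
   L(Z,\rho \otimes \chi) = \det \bigl( 1 - Z \varphi \mid H^1(\mathscr{C}_{\overline{\mathbb{F}}_q}, j_*(\rho \otimes \chi)) \bigr),
\end{equation*}
where $j$ is the inclusion of $\mathscr{C} - S(\chi)$ and $\varphi$ is the geometric Frobenius. The roots of this polynomial are $\ell$-adic units, of complex absolute value $q^{-1/2}$ by \cite[3.2.3]{del}. We may assume that $Z_0$ has these two properties.

Let $V$ be the twist of $\rho$ by the character $\varphi_v \mapsto Z_0^{\deg v}$, realized over a sufficiently large $E$. Both $V$ and $V^*$ are pure of weight $-1$. Over any finite extension of $k$ their inertia invariants have weights at most $-1$ \cite[1.8.1]{del}, so $V$ is locally acyclic.

If $L(Z_0,\rho \otimes \chi) = 0$, then $\varphi$ has the eigenvalue $1$ on $H^1(\mathscr{C}_{\overline{\mathbb{F}}_q}, j_*(V \otimes \chi))$. By Poincar\'e duality the same holds for $V^* \otimes \chi^{-1}$. These two groups inject into the corresponding geometric cohomology groups of $\mathscr{C} - S(\chi)$. By Hochschild-Serre, the $\varphi$-invariants of the latter are quotients of the groups in \eqref{exceptional}. \qed

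\medskip

From here to the end of \S~6, $V$ is a fixed irreducible locally acyclic representation, of dimension $n$. Being irreducible, it has finitely many stable lattices up to homothety.

\subsection{Lemma} \emph{For all $\chi \in \X$ and all $v$, the groups $H^0(\Gamma_v,V \otimes \chi)$ and $H^1(\Gamma_v,V \otimes \chi)$ vanish. There is an integer $b \geq 1$ with the following property. If $T$ is a stable lattice, $v \in S(\chi)$, and $t \in V \otimes \chi$ satisfies $\partial t(\Gamma_v) \subset T$, then $\lambda^b t \in T$. The same holds for $V^*$.}

\medskip

\noindent\emph{Proof.} The groups $H^0$ and $H^2$ vanish by hypothesis and local duality, and the local Euler characteristic is zero. If $v \in S(\chi) - S_0$, some element of $I_v$ acts on $V \otimes \chi$ as $\zeta$, so $\lambda t \in T$. If $v \in S_0$, all $\chi \in \X$ are trivial on a fixed open subgroup of $\Gamma_v$, and this subgroup has finitely many fixed points in $V/T$. \qed

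\subsection{Reciprocity} We enlarge $S_0$ so that the ring of $S_0$-integers has class number one. Let $S \supset S_0$ be finite and let $M = (\OO/\lambda^j)(1)$. We use three standard facts \cite[Chapter~VIII]{nsw}. The group $H^3(\Gamma_S,M)$ vanishes. The group $H^2(\Gamma_S,M)$ injects into $\bigoplus_{v \in S} H^2(\Gamma_v,M)$. The sum of the invariants $\inv_v \colon H^2(\Gamma_v,M) \to \OO/\lambda^j$ vanishes on its image.

Let $\Omega$ be an $M$-valued $3$-cocycle on $\Gamma_S$. For each $v \in S$, let $\Omega_v$ be a $2$-cochain on $\Gamma_v$ with $\partial \Omega_v = \Omega$. Choose a cochain $\epsilon$ on $\Gamma_S$ with $\partial \epsilon = \Omega$, and put
\begin{equation} \label{integral}
   \int (\Omega, \Omega_v) = \sum_{v \in S} \inv_v(\Omega_v - \epsilon).
\end{equation}
This does not depend on $\epsilon$. Call a cochain on $\Gamma_v$ \emph{unramified} if it is inflated from $\Gamma_v/I_v \simeq \widehat{\mathbb{Z}}$. An unramified $2$-cocycle is a coboundary. Hence \eqref{integral} is unchanged if a place $P$ is added to $S$, provided that $\Omega_P$ is unramified.

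\section{Grids of characters}

\subsection{Typical characters} A \emph{datum} is a family $\theta = (\theta_v)$ of characters of order dividing $\ell^a$ of the multiplicative groups of the residue fields, almost all trivial. Its degree is $\sum_{\theta_v \neq 1} \deg v$. Restriction to local units attaches a datum to each $\chi \in \X$. This map has finite kernel and finite cokernel, because $\mathbb{F}_q^\times$ and ${\rm Pic}(\mathscr{C})$ are finitely generated.

Fix an integer $N \geq 1$. For $1 \leq i \leq N$, the $i$-th \emph{window} is the set of places $P$ with
\begin{equation*}
   c^{i/(N+1)} < \deg P \leq c^{(i+1)/(N+1)} .
\end{equation*}
Let $n_i(\chi)$ be the number of places in this window at which the datum of $\chi$ has order exactly $\ell$. We call $\chi \in \X(c)$ \emph{typical} if it ramifies at no more than $(\log c)^2$ places and $n_i(\chi) \geq 1$ for all $i$.

\medskip

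\noindent{\bf Lemma.} \emph{We have $\# \X(c+1) \ll \# \X(c)$. The proportion of typical characters in $\X(c)$ tends to $1$.}

\medskip

\noindent\emph{Proof.} Give each non-trivial $\theta_v$ a weight in $[0,2]$, and give a datum the product of the weights of its non-trivial components. Let $g(v)$ be the sum of the weights at $v$, and let $D_g(j)$ be the total weight of the data of degree $j$. Put $\Pi_g(c) = \prod_{\deg v \leq c} (1 + g(v)/q_v)$. Then
\begin{equation*}
   j D_g(j) \leq \sum_v \deg v \cdot g(v) D_g(j - \deg v) \ll \sum_{i < j} q^{j-i} D_g(i) \leq q^j \Pi_g(j) .
\end{equation*}
So the data of degree at most $c$ have total weight $O(q^c c^{-1} \Pi_g(c))$.

Write $f$ for $g$ when all weights are $1$. We claim that the bound is then sharp. Give the mass $q^{-\deg \theta}$ to each datum supported on places of degree at most $\delta c$. The total mass is $\Pi_f(\delta c)$ and the mean degree is $O(\delta c)$. So for a small fixed $\delta$, the data of degree at most $c/3$ carry mass at least $\Pi_f(\delta c)/2 \gg \Pi_f(c)$. Let $e$ be the order of $q$ modulo $\ell$. To each such $\theta$ adjoin one place whose degree is the largest multiple of $e$ not exceeding $c - \deg \theta$. This can be done in $\gg q^{c - \deg \theta}/c$ ways, and the resulting data are distinct. The claim follows.

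The finiteness of the kernel and cokernel now gives $\# \X(c) \asymp q^c c^{-1} \Pi_f(c)$, which implies the first assertion. It also shows that the mean weight of an element of $\X(c)$ is $O(\Pi_g(c)/\Pi_f(c))$. If all weights are $2$, this is $c^{O(1)}$, so almost all $\chi$ ramify at no more than $(\log c)^2$ places. Next give the weight $0$ to characters of order $\ell$ in the $i$-th window, and $1$ to the others. The sum of $1/q_P$ over the places in the window with $e \mid \deg P$ tends to infinity, so $\Pi_g(c)/\Pi_f(c) \to 0$. \qed

\subsection{Grids} The finiteness of the cokernel for $a = 1$ allows us to enlarge $S_0$, for the last time, so that the following holds. Let $x = (P,\theta)$ consist of a place $P \notin S_0$ and a character $\theta$ of order $\ell$ of the multiplicative group of its residue field. Then there is a character $\psi_x$ of $\Gamma$ of order $\ell$, unramified outside $S_0 \cup \{P\}$, whose datum at $P$ is $\theta$. Fix one, and write
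\begin{equation*}
   \psi_x = 1 + \lambda u_x .
\end{equation*}
Modulo $\lambda$, the function $u_x$ is a homomorphism $\Gamma \to \mathbb{F}_\ell \subset \Lambda$.

Assume that $c$ is so large that $S_0$ meets no window. Let $\chi \in \X(c)$ be typical. For each $i$ choose one of the $n_i(\chi)$ places above, of degree $d_i$ say, together with the datum of $\chi$ there. Divide $\chi$ by the $N$ corresponding characters $\psi_x$, and call the quotient $\chi_0$. Put $\Sigma = S(\chi_0)$. Let $A_i$ be the set of all pairs $(P,\theta)$ as above with $\deg P = d_i$ and $P \notin \Sigma$. The \emph{grid} defined by $(\chi_0,d_1,\dots,d_N)$ is the set $A_1 \times \cdots \times A_N$. To its point $x = (x_i)$, where $x_i = (P_i,\theta_i)$, we attach the character
\begin{equation*}
   \chi_x = \chi_0 \psi_{x_1} \cdots \psi_{x_N}, \qquad \text{for which} \quad S(\chi_x) = \Sigma \cup \{ P_1,\dots,P_N \}.
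\end{equation*}

\noindent{\bf Lemma.} \emph{Suppose that for all large $c$, in every grid, $\chi_x$ is exceptional for a proportion at most $\delta$ of the points $x$. Then the exceptional characters have upper density $O(\delta)$, with an implied constant independent of $N$.}

\medskip

\noindent\emph{Proof.} The tuple $(\chi_x,P_1,\dots,P_N)$ determines both the grid and $x$. Give it the weight $\prod_i n_i(\chi_x)^{-1}$, which is constant on each grid. A typical $\chi \in \X(c)$ receives total weight $1$, and any character receives total weight at most $1$. All the $\chi_x$ lie in $\X(c + \deg S_0)$. So at most $\delta \, \# \X(c + \deg S_0)$ typical characters are exceptional. Now apply Lemma~2.1. \qed

\medskip

Until \S~6, $N$ is fixed and $c \to \infty$. A quantity is \emph{moderate} if it is $O(\exp((\log c)^C))$, and \emph{negligible} if it is $O(\exp(-c^{1/C}))$. Here $C$ and the implied constants may depend only on $k$, $V$, $S_0$, $\ell^a$ and $N$. A fixed positive power of a negligible quantity is negligible, and so is its product with a moderate quantity.

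\subsection{Choice of decomposition groups} Let $k_1$ be the finite Galois extension of $k$ cut out by $\mu_\ell$ and by the modules $T/\varpi T$, for all stable lattices $T$. For $S \supset S_0$, let $k(S)$ be the compositum of the Galois $\ell$-extensions of $k_1$ that are unramified outside $S$ and have degree at most $\# {\rm GL}_{2^N n + 2}(\Lambda)$. It is Galois over $k$. The group $\Gal(k(S)/k_1)$ has bounded exponent and bounded nilpotency class. By class field theory it has $O(\# S)$ generators. Hence $[k(S):k]$ is moderate when $\# S = O((\log c)^2)$.

\medskip

\noindent{\bf Lemma.} \emph{Given a grid, the primes of $k^s$ above its places can be chosen so that the following holds. Let $1 \leq i \leq N$, and let $S$ be the union of $\Sigma$ and at most $3N$ places occurring in the sets $A_j$, $j \neq i$. Let $F$ be a function on $\Gal(k(S)/k)$ with $|F| \leq 1$, and let $\kappa \in \Gamma$ be a commutator. Then the average of $F(\kappa \varphi_P) - F(\varphi_P)$, over the places $P$ occurring in $A_i$, is negligible.}

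\medskip

\noindent\emph{Proof.} Choose the primes independently at random, using the Haar measure of $\Gamma$. Then $\varphi_P$ is uniformly distributed in its conjugacy class. For $g \in \Gal(k(S)/k)$, let $\nu(g)$ be the proportion of $P$ with $\varphi_P = g$.

The extension $k(S)/k_1$ is tame and $\deg S = O(c)$, so the genus of $k(S)$ is moderate. Let $H$ be the geometric Galois group of $k(S)/k$. The Chebotarev theorem with Weil's error term \cite[Proposition~6.4.8]{fj} shows that the expectation of $\nu(g)$ is zero off one coset of $H$. On that coset it is $1/\# H$, up to $q^{-d_i/2}$ times a moderate quantity.

By Hoeffding's inequality, $\nu(g)$ differs from its expectation by more than $q^{-d_i/4}$ with probability at most $2\exp(-q^{d_i/3})$, for large $c$. There are $\exp(O(c))$ triples $(i,S,g)$, so some choice of primes avoids all these events. Since $\kappa$ maps into $H$, the lemma follows. \qed

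\medskip

We make such a choice for each grid.

\subsection{Box norms} Let $A = A_1 \times \cdots \times A_m$. Two points $x^0, x^1 \in A$ span a \emph{cube}, with vertices $x^\omega = (x_i^{\omega_i})_i$ for $\omega \in \{0,1\}^m$. We write $P_i^j$ for the place of $x_i^j$, and $|\omega| = \sum \omega_i$. The cube is \emph{non-degenerate} if $P_i^0 \neq P_i^1$ for all $i$. Degenerate cubes form a negligible proportion. For $F \colon A \to \mathbb{C}$, put
\begin{equation*}
   \| F \|_\square^{2^m} = \Avg_{x^0,x^1} \prod_\omega \mathcal{C}^{|\omega|} F(x^\omega),
\end{equation*}
where $\Avg$ denotes the average and $\mathcal{C}$ is complex conjugation.

A function on $A$ is \emph{cylindrical} if it is a product of functions bounded by $1$, each of which is independent of at least one variable. Let $\| F \|_*$ be the infimum of $\sum |c_j|$ over all ways of writing $F = \sum c_j F_j$ with $F_j$ cylindrical. This norm is submultiplicative. Applying the Cauchy-Schwarz inequality once in each variable gives the well known bound (see \cite{gow})
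\begin{equation} \label{box}
   \bigl| \Avg_x F(x) F'(x) \bigr| \leq \| F \|_\square \, \| F' \|_* .
\end{equation}

\section{Approximate cocycles}

In \S\S~3--5 we fix a grid, an arbitrary ordering of its factors, a stable lattice $T \subset V$, and an integer $m$ with $5 \leq m \leq N$. We also fix the variables $x_i$ for $i > m$, and we absorb their characters into $\chi_0$ and their places into $\Sigma$. Thus $x$ now ranges over $A = A_1 \times \cdots \times A_m$. Finally, we fix four elements $g_1,\dots,g_4 \in \Gamma$. All estimates are uniform in these choices.

At the point $x$, the group $\Gamma$ acts on $T$ through the twist by $\chi_x$, and on $T^*$ through the twist by $\chi_x^{-1}$. The modules $\overline{T} = T/\lambda T$ and $\overline{T}{}^* = T^*/\lambda T^*$ do not depend on $x$.

\subsection{Solutions} A \emph{solution of level $m$} at $x$ consists of a $1$-cocycle $w \colon \Gamma \to T/\lambda^m T$, elements $t_v \in \lambda^{-b}T/\lambda^m T$ for $v \in \Sigma$, and elements $t_1,\dots,t_m \in T/\lambda^m T$, such that
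\begin{equation} \label{solution}
   w = \partial t_v \text{ on } \Gamma_v, \qquad w = \partial t_i \text{ on } I_{P_i}, \qquad w = 0 \text{ on } I_P \text{ for } P \notin S(\chi_x).
\end{equation}
Then $w$ factors through $\Gamma_{S(\chi_x)}$. On $\Gamma_{P_i}$, the cocycle $w - \partial t_i$ vanishes on inertia, so it takes values in the inertia invariants. Therefore
\begin{equation} \label{almost}
   w \equiv \partial t_i \pmod{\lambda^{m-1}} \quad \text{on } \Gamma_{P_i}.
\end{equation}
A \emph{dual solution} $(w^*,t_v^*,t_i^*)$ is defined in the same way with $T^*$. We say that a solution \emph{lifts} if it is the reduction of a system satisfying \eqref{solution} modulo $\lambda^{m+b+1}$, in which moreover $w = \partial t_i$ on all of $\Gamma_{P_i}$. We use the same term for dual solutions.

Since $\chi_0$ has $\ell$-power order, it is trivial modulo $\varpi$. So $\overline{T}$ is an iterated extension of copies of the untwisted module $T/\varpi T$. The group $H^1(\Gamma_{S_0},T/\varpi T)$ is finite, and allowing ramification at one more place multiplies its order by at most $\# (T/\varpi T)$. Hence $Z^1(\Gamma_\Sigma,\overline{T})$ has order $\exp(O(\# \Sigma))$, and so does $Z^1(\Gamma_\Sigma,\overline{T}{}^*)$. We can thus choose a set $\mathcal{F} \subset \Gamma$ with $O(\# \Sigma)$ elements, containing $g_1,\dots,g_4$, on which no non-zero element of these two groups vanishes identically.

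The \emph{coordinates} of a solution are
\begin{equation*}
   \alpha = \bigl( (w(g))_{g \in \mathcal{F}}, (t_v)_{v \in \Sigma}, (t_i)_{i \leq m} \bigr).
\end{equation*}
They lie in a finite $\OO$-module $\A$, independent of $x$, of order $\exp(O((\log c)^2))$. Let $\A_x \subset \A$ be the submodule of coordinates of solutions at $x$. Define $\A_x^* \subset \A^*$ similarly.

Put $p_i = g_i t_i - w(g_i) \in \overline{T}$ for $i \leq 4$, and
\begin{equation*}
   \delta \alpha = p_2 - p_1, \qquad \delta' \alpha = p_4 - p_3 .
\end{equation*}
The linear maps $\delta, \delta' \colon \A \to \overline{T}$ do not depend on $x$. We use the same letters for the analogous maps $\A^* \to \overline{T}{}^*$.

\subsection{Expansions} A function from $A$ to an $\OO$-module is an \emph{expansion} if it has the form
\begin{equation*}
   x \longmapsto \sum_{I \subset \{1,\dots,m\}} \lambda^{\# I} F_I(x),
\end{equation*}
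where $F_I$ depends only on the $x_i$ with $i \in I$. Sums and bilinear products of expansions are expansions. The basic example is $\chi_x = \chi_0 \prod_i (1 + \lambda u_{x_i})$.

\medskip

\noindent{\bf Lemma.} \emph{Fix $\alpha \in \A$ and a character $\chi_v$ of $\Gamma_v$ for each $v \in \Sigma$. There are expansions $x \mapsto w_x$ and $x \mapsto r_x$, with values in $\OO/\lambda^m$-modules, with the following property. If $\chi_x$ restricts to $\chi_v$ for all $v \in \Sigma$, then $\alpha \in \A_x$ if and only if $r_x = 0$. In that case the solution with coordinates $\alpha$ is unique, and its cocycle is $w_x$.}

\medskip

\noindent\emph{Proof.} We may assume that each $\partial t_v$, computed with $\chi_v$, takes values in $T/\lambda^m T$. Otherwise there is no solution, and we take $r_x$ to be a non-zero constant.

Let $\mathcal{M}$ be the module of continuous maps $w \colon \Gamma \to T/\lambda^m T$. Define
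\begin{equation*}
   D_x w = \bigl( \partial w, \ w|_{\mathcal{F}}, \ (w|_{\Gamma_v})_{v \in \Sigma}, \ (w|_{I_P})_{P \notin \Sigma} \bigr).
\end{equation*}
The conditions on $w$ form a linear system $D_x w = y_x$. The components of $y_x$ are independent of $x$, except for those on the groups $I_P$, which equal $\lambda \sum_i u_{x_i} t_i$. So $y_x$ is an expansion. The operator $D_x$ is also an expansion. Its term for $I = \emptyset$ is the operator $D$ obtained by using $\chi_0$ in place of $\chi_x$.

An element of $\ker D$ killed by $\lambda$ is a cocycle in $Z^1(\Gamma_\Sigma,\overline{T})$ that vanishes on $\mathcal{F}$. So $D$ is injective. The module $\mathcal{M}$ is free over the self-injective Artinian ring $\OO/\lambda^m$, so $D$ has a left inverse $H$. Then $H D_x$ is congruent to $1$ modulo $\lambda$. Its inverse is a finite geometric series, hence an expansion. Take $w_x = (H D_x)^{-1} H y_x$ and $r_x = D_x w_x - y_x$. \qed

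\subsection{Cells} Partition $A$ into \emph{cells} according to the following invariants of $x$:
\begin{itemize}
   \item[(a)] the restrictions of the $\psi_{x_i}$ to the groups $\Gamma_v$, $v \in \Sigma$;
   \item[(b)] the values $\psi_{x_i}(\varphi_{P_j})$ for $i \neq j$;
   \item[(c)] the modules $\A_x$ and $\A_x^*$.
\end{itemize}
For a cell $Y$, we write $\A_Y$ and $\A_Y^*$ for the modules in (c), and $1_Y$ for its characteristic function.

\medskip

\noindent{\bf Lemma.} \emph{The number of cells is moderate, and so is $\| 1_Y \|_*$ for each cell $Y$.}

\medskip

\noindent\emph{Proof.} The number of submodules of $\A$ is moderate, as is the number of chains of submodules. This gives the first assertion.

Prescribing (a) and (b) is a cylindrical condition. Once (a) is prescribed, the condition $\alpha \in \A_x$ reads $r_x = 0$. Its characteristic function is the average of $\xi(r_x)$ over the characters $\xi$ of the finite group generated by the values of the terms of $r_x$. Each $\xi(r_x)$ is cylindrical, because the term with $\# I = m$ is zero. Taking products, the condition $\A_x \supset \A'$ has norm at most $1$, for any submodule $\A'$. By M\"obius inversion in the lattice of submodules, the condition $\A_x = \A_Y$ has moderate norm. The same applies to $\A_x^*$. \qed

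\section{The pairing and its alternating sums}

\subsection{Definition} The following pairing is of Cassels-Tate type, as in \cite{flach,smith}. Take a solution and a dual solution at $x$, with coordinates $\alpha$ and $\alpha^*$. Lift $w$ to a cochain $\tilde{w} \colon \Gamma_{S(\chi_x)} \to T$, and lift each $t_v$ to $\lambda^{-b}T$. The cochains
\begin{equation*}
   o = \lambda^{-m} \partial \tilde{w}, \qquad o_v = \lambda^{-m} (\tilde{w} - \partial t_v) \quad (v \in \Sigma)
\end{equation*}
take values in $T$, and $\partial o_v = o$ on $\Gamma_v$. Reduce modulo $\lambda$ and put
\begin{equation} \label{omegas}
   \Omega = o \cup w^*, \qquad \Omega_v = o_v \cup w^*, \qquad \Omega_{P_i} = o \cup t_i^* .
\end{equation}
Then $\partial \Omega_v = \Omega$, and $\partial \Omega_{P_i} = \Omega$ by \eqref{almost}. Define $B_x(\alpha,\alpha^*) \in \Lambda$ to be the value of \eqref{integral} on these cochains, with $S = S(\chi_x)$.

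If $\tilde{w}$ is changed by $\lambda^m f$, we change $\epsilon$ by $f \cup w^*$. The terms at $\Sigma$ are then unchanged, and the term at $P_i$ changes by $\partial(f \cup t_i^*)$. If the lift of $t_v$ is changed by $\lambda^m t$, then $\Omega_v$ changes by $-\partial(t \cup w^*)$. So $B_x$ is a well defined bilinear form on $\A_x \times \A_x^*$.

\subsection{Lemma} \emph{If the solution lifts, then $B_x(\alpha,\cdot) = 0$. If the dual solution lifts, then $B_x(\cdot,\alpha^*) = 0$.}

\medskip

\noindent\emph{Proof.} In the first case we can arrange that $o$ and the $o_v$ vanish modulo $\lambda$. In the second case, \eqref{omegas} makes sense modulo $\lambda^{m+b+1}$ and defines a lift $\widetilde{B} \in \OO/\lambda^{m+b+1}$ of $B_x(\alpha,\alpha^*)$. To compute $\lambda^{m+b} \widetilde{B}$ we may take $\epsilon = \lambda^b \tilde{w} \cup w^*$. The local cocycles are then $-\partial(\lambda^b t_v \cup w^*)$ and $\partial(\lambda^b \tilde{w} \cup t_i^*)$. So $\lambda^{m+b} \widetilde{B} = 0$, that is, $\widetilde{B} \equiv 0$ modulo $\lambda$. \qed

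\medskip

Define a $\Lambda(1)$-valued bilinear form on $\A \times \A^*$ by
\begin{equation} \label{beta}
   \beta(\alpha,\alpha^*) = \langle \delta' \alpha, \delta \alpha^* \rangle + (-1)^m \langle \delta \alpha, \delta' \alpha^* \rangle .
\end{equation}
Let $x = (P,\theta) \in A_m$. Then $\Gamma_P$ acts trivially on $\mu_\ell$. By local duality there is an isomorphism $\iota_x \colon \mu_\ell \to \mathbb{F}_\ell$ such that
\begin{equation*}
   \inv_P(u_x \cup f) = \iota_x(f(\varphi_P))
\end{equation*}
for every unramified homomorphism $f \colon \Gamma_P \to \mu_\ell$. The left side depends only on the restriction of $u_x$ to $I_P$. For fixed $P$, each isomorphism occurs for exactly one $\theta$. We extend $\iota_x$ linearly to $\Lambda(1) \to \Lambda$.

Write $\underline{x} = (x_1,\dots,x_{m-1})$. Given a cell $Y$, call a pair $(\underline{x}^0,\underline{x}^1)$ \emph{admissible} if it extends to a non-degenerate cube with all vertices in $Y$.

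\subsection{Proposition} \emph{Let $(\underline{x}^0,\underline{x}^1)$ be admissible, and put $S' = \Sigma \cup \{ P_i^0,P_i^1 \mid i < m \}$. There is a commutator $\kappa \in \Gamma$, and for each $(\alpha,\alpha^*) \in \A_Y \times \A_Y^*$ there is a function $\Phi \colon \Gal(k(S')/k) \to \Lambda(1)$, with the following properties.}
\begin{itemize}
   \item[(i)] \emph{For every non-degenerate cube in $Y$ that extends $(\underline{x}^0,\underline{x}^1)$,}
   \begin{equation*}
      \sum_{\omega \in \{0,1\}^m} (-1)^{m-|\omega|} B_{x^\omega}(\alpha,\alpha^*) = \iota_{x_m^1} \Phi(\varphi_{P_m^1}) - \iota_{x_m^0} \Phi(\varphi_{P_m^0}).
   \end{equation*}
   \item[(ii)] \emph{$\Phi(\kappa g) = \Phi(g) + \beta(\alpha,\alpha^*)$ for all $g$.}
   \item[(iii)] \emph{The image of $\kappa$ in $\Gamma_S$ is trivial if $S$ omits one of $P_1^1,\dots,P_{m-1}^1$.}
\end{itemize}

\medskip

The proof occupies the rest of this section. Fix a cube as in (i), and let $S = S' \cup \{P_m^0,P_m^1\}$. At each vertex take the solution and the dual solution with coordinates $\alpha$ and $\alpha^*$. Choose lifts as in \S~4.1, using the same lifts of $t_v$ and $t_i$ at all vertices.

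\subsection{Cocycles on a face} Let $R$ be the $\OO$-algebra of functions on $\{0,1\}^{m-1}$ generated by the functions $X_i(\omega) = \lambda \omega_i$. We have $X_i^2 = \lambda X_i$, and the square-free monomials form a basis. Thus
\begin{equation*}
   R/\lambda R = \Lambda[X_1,\dots,X_{m-1}]/(X_1^2,\dots,X_{m-1}^2).
\end{equation*}
Let ${\rm tr}(f)$ be the coefficient of $X_1 \cdots X_{m-1}$ in $f \in R$. If an $\OO$-valued function $f$ depends only on the $\omega_i$ with $i \in I$, then $\lambda^{\# I} f \in R$. Indeed, it is a combination of products over $i \in I$ of factors $X_i$ or $\lambda - X_i$. In particular, every $\OO$-valued $f$ satisfies
\begin{equation} \label{top}
   \lambda^{m-1} f \equiv X_1 \cdots X_{m-1} \sum_\omega (-1)^{m-1-|\omega|} f(\omega) \pmod{\lambda R}.
\end{equation}

For $j = 0,1$, the characters at the vertices of the face $\omega_m = j$ form a character $\Gamma \to R^\times$. It defines an action of $\Gamma$ on $T \otimes R$, with differential $\partial_j$. The second character is the first multiplied by
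\begin{equation*}
   \psi_{x_m^1} \psi_{x_m^0}^{-1} = 1 + \lambda u, \qquad u \equiv u_{x_m^1} - u_{x_m^0} \pmod \lambda .
\end{equation*}
By invariants (a) and (b) of the cell, $u$ vanishes on $\Gamma_v$ for all $v \in S'$.

The two actions agree on $\TT = T \otimes R/\lambda R$. The resulting action depends only on $(\underline{x}^0,\underline{x}^1)$, and it factors through $\Gamma_{S'}$. Define $\TT^*$ in the same way. Composing the natural pairing with ${\rm tr}$ gives a perfect equivariant pairing $\TT \times \TT^* \to \Lambda(1)$, which we use to form cup products. We call $X_1 \cdots X_{m-1} \TT$ the \emph{top part} of $\TT$. It is orthogonal to the kernel of the map $\TT^* \to \overline{T}{}^*$ that sends all $X_i$ to $0$.

Let $W_j$ be the family of the lifts $\tilde{w}$ on the face $\omega_m = j$. By Lemma~3.2 these lifts are, modulo $\lambda^m$, the values of one expansion. Its terms with $m \notin I$ lie in $T \otimes R$. Its terms with $m \in I$ lie in $\lambda (T \otimes R)$, as do all multiples of $\lambda^m$. Hence $W_j$ takes values in $T \otimes R$, and
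\begin{equation*}
   W_1 = W_0 + \lambda y
\end{equation*}
for a cochain $y \colon \Gamma_S \to T \otimes R$. The common reduction $W \colon \Gamma \to \TT$ depends on the cube only through $(\underline{x}^0,\underline{x}^1)$. It is a cocycle, since $\partial_j W_j$ is divisible by $\lambda^m$ at each vertex. Each of $P_m^0$ and $P_m^1$ is absent from one of the two faces, so $W$ factors through $\Gamma_{S'}$.

The dual solutions give $W^* \in Z^1(\Gamma_{S'},\TT^*)$ in the same way. Its image in $\overline{T}{}^*$ is the reduction of $w^*$ modulo $\lambda$, which is the same at all vertices.

Let $P = P_i^j$, with $i \leq m$. On $\Gamma_P$ put
\begin{equation*}
   U = W - \partial t_i, \qquad U^* = W^* - \partial t_i^* .
\end{equation*}
At every vertex we have $w = \partial t_i$ on $I_P$, both sides being zero if the vertex does not involve $P$. So $U$ and $U^*$ vanish on $I_P$. They are therefore unramified cocycles with values in the inertia invariants. By \eqref{almost}, the image of $U^*$ in $\overline{T}{}^*$ is zero. If $i = m$, then \eqref{almost} holds on the whole face $\omega_m = j$, so by \eqref{top} both $U$ and $U^*$ take values in the top parts.

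The class of $W \cup W^*$ is trivial at each place of $S'$. At $P_i^j$ it is the class of the unramified cocycle $U \cup U^*$. At $v \in \Sigma$, the cocycles and the characters are the same at all vertices, and ${\rm tr}$ vanishes on constants. By \S~1.4 we can choose a cochain $z \colon \Gamma_{S'} \to \Lambda(1)$, depending only on $W$ and $W^*$, with
\begin{equation} \label{z}
   \partial z = W \cup W^* .
\end{equation}
Define the $1$-cochain
\begin{equation} \label{Phi}
   \Phi = z + W \cup t_m^* - t_m \cup (W^* - \partial t_m^*)
\end{equation}
on $\Gamma_{S'}$. By \eqref{z}, the formula
\begin{equation*}
   g \longmapsto \begin{pmatrix} g & \langle W(g), g \,\cdot\, \rangle & -z(g) \\ & g & W^*(g) \\ & & 1 \end{pmatrix}
\end{equation*}
defines a representation of $\Gamma_{S'}$ on $\Lambda(1) \oplus \TT^* \oplus \Lambda$, and $\Phi$ factors through its image. The group $\Gal(k^s/k_1)$ acts trivially on the composition factors, hence through an $\ell$-group. So $\Phi$ factors through $\Gal(k(S')/k)$.

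\subsection{Proof of (i)} We may compute every $B_{x^\omega}$ with the set $S$. At a place $P = P_i^j$ that does not belong to the vertex, we take $\Omega_P = o \cup t_i^*$. This cochain is unramified. It satisfies $\partial \Omega_P = \Omega$, because $w^* \equiv \partial t_i^*$ modulo $\lambda$ on $\Gamma_P$.

On the face $\omega_m = j$, the cochain $\lambda^{-1} \partial_j W_j$ is $\lambda^{m-1}$ times the family of the cochains $o$. Moreover
\begin{equation*}
   \lambda^{-1} (\partial_1 W_1 - \partial_0 W_0) \equiv \partial y + u \cup W \pmod{\lambda (T \otimes R)}.
\end{equation*}
For $v \in \Sigma$, the restriction of $y$ to $\Gamma_v$ is $\lambda^{m-1}$ times the difference of the two families of cochains $o_v$. By \eqref{top}, the left side of (i) is therefore the value of \eqref{integral} on
\begin{equation*}
   \Omega = (\partial y + u \cup W) \cup W^*, \qquad \Omega_v = y \cup W^*, \qquad \Omega_{P_i^j} = (\partial y + u \cup W) \cup t_i^* .
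\end{equation*}
Take $\epsilon = y \cup W^* - u \cup z$. For $v \in \Sigma$ we get $\Omega_v - \epsilon = u \cup z = 0$.

Now let $P = P_i^j$. On $\Gamma_P$ we can write $y = y' + u \cup t_i$, where
\begin{equation*}
   \lambda y' = (W_1 - \partial_1 t_i) - (W_0 - \partial_0 t_i).
\end{equation*}
Using $\partial(y \cup t_i^*) = \partial y \cup t_i^* - y \cup \partial t_i^*$, we find
\begin{equation} \label{localterm}
   \Omega_P - \epsilon = \partial(y \cup t_i^*) - y' \cup U^* + u \cup (z + W \cup t_i^* - t_i \cup U^*).
\end{equation}
At each vertex, $\tilde{w} - \partial t_i$ is constant on the cosets of $I_P$ modulo $\lambda^m$. By \eqref{top}, the image of $y'$ in $\TT$ is constant on these cosets modulo the top part. The values of $U^*$ are fixed by $I_P$ and orthogonal to the top part. So $y' \cup U^*$ is an unramified cochain.

If $i < m$, then $u$ vanishes on $\Gamma_P$, and the class of \eqref{localterm} is zero. If $i = m$, the last term of \eqref{localterm} is $u \cup \Phi$. On $\Gamma_P$ we have $\partial \Phi = U \cup U^* = 0$, since both factors take values in the top parts. So $\Phi$ restricts to an unramified homomorphism on $\Gamma_P$. Then $y' \cup U^*$ is an unramified cocycle, and the invariant of \eqref{localterm} is
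\begin{equation*}
   \inv_P(u \cup \Phi) = (-1)^{1-j} \, \iota_{x_m^j} \Phi(\varphi_P).
\end{equation*}
This proves (i).

\subsection{Proof of (ii) and (iii)} For $i < m$, choose $\gamma_i \in I_{P_i^1}$ with $\psi_{x_i^1}(\gamma_i) = \zeta$. It acts as the scalar $1 + X_i$ on $\TT$, as $1 - X_i$ on $\TT^*$, and trivially on $\mu_\ell$. For $i \leq 4$, replace $\gamma_i$ by $g_i \gamma_i g_i^{-1}$. The cocycle relation then gives
\begin{equation*}
   W(\gamma_i) = X_i {\bf p}_i, \qquad W^*(\gamma_i) = -X_i {\bf p}_i^* \qquad (i \leq 4),
\end{equation*}
where ${\bf p}_i = g_i t_i - W(g_i)$ and ${\bf p}_i^* = g_i t_i^* - W^*(g_i)$. These lift the elements used in \S~3.1 to define $\delta$ and $\delta'$.

If $g$ and $g'$ act by scalars, then $[g,g'] = g g' g^{-1} g'^{-1}$ acts trivially, and
\begin{equation*}
   W([g,g']) = (g-1) W(g') - (g'-1) W(g).
\end{equation*}
The same formula holds for $W^*$. Put
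\begin{equation*}
   h = [\gamma_1,\gamma_2], \qquad h' = [\gamma_{m-1},[\dots,[\gamma_5,[\gamma_3,\gamma_4]] \dots ]], \qquad \kappa = [h,h'],
\end{equation*}
where $h' = [\gamma_3,\gamma_4]$ if $m = 5$. The element $\kappa$ is trivial in any quotient in which some $\gamma_i$ is trivial, which proves (iii). We have
\begin{align*}
   W(h) & = X_1 X_2 ({\bf p}_2 - {\bf p}_1), & W(h') & = X_3 \cdots X_{m-1} ({\bf p}_4 - {\bf p}_3), \\
   W^*(h) & = X_1 X_2 ({\bf p}_2^* - {\bf p}_1^*), & W^*(h') & = (-1)^{m-5} X_3 \cdots X_{m-1} ({\bf p}_4^* - {\bf p}_3^*).
\end{align*}
The element $\kappa$ acts trivially, and $W(\kappa) = W^*(\kappa) = 0$. By \eqref{z},
\begin{equation*}
   z(\kappa) = \langle W(h'), W^*(h) \rangle - \langle W(h), W^*(h') \rangle = \beta(\alpha,\alpha^*),
\end{equation*}
and $z(\kappa g) = z(\kappa) + z(g)$. The other terms of \eqref{Phi} are unchanged when $g$ is replaced by $\kappa g$. This proves (ii), and completes the proof of Proposition~4.3. \qed

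\section{Translation invariance of the pairing}

Choose a generator of $\mu_\ell$ in order to regard $\beta$ as $\Lambda$-valued. Another choice multiplies $\beta$ by an element of $\mathbb{F}_\ell^\times$. For a cell $Y$, let $\mathcal{B}_Y$ be the group of $\Lambda$-valued bilinear forms on $\A_Y \times \A_Y^*$. It is killed by $\ell$ and has moderate order. We write $\mathbb{P}$ for the uniform probability on $A$.

\subsection{Proposition} \emph{Let $\xi$ be a character of $\mathcal{B}_Y$ with $\xi(\beta) \neq 1$. Then $\Avg_x 1_Y(x) \xi(B_x)$ is negligible.}

\medskip

\noindent\emph{Proof.} Extend $\xi$ to the group of all functions $\A_Y \times \A_Y^* \to \Lambda$. For an admissible pair, regard $\Phi(g)$ as a function of $(\alpha,\alpha^*)$. For $x^0 \in A$ and $x \in A$, put
\begin{equation*}
   F_{x^0}(x) = \xi \bigl( \iota_{x_m} \Phi(\varphi_{P_m}) \bigr)
\end{equation*}
if $(\underline{x}^0,\underline{x})$ is admissible, with $\Phi$ attached to that pair. Put $F_{x^0}(x) = 0$ otherwise.

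By \eqref{box} and Proposition~4.3(i), and up to a negligible contribution from degenerate cubes, $| \Avg_x 1_Y(x) \xi(B_x) |^{2^m}$ is at most
\begin{equation*}
   \Avg_{x^0} \Bigl| \Avg_{x^1} F_{x^0}(x^1) \, \overline{F_{x^0}(\underline{x}^1,x_m^0)} \prod_\omega 1_Y(x^\omega) \Bigr| .
\end{equation*}
For fixed $x^0$, every factor other than $F_{x^0}(x^1)$ and $1_Y(x^1)$ is a cylindrical function of $x^1$. By \eqref{box}, the inner average is at most $\| 1_Y \|_* \| F_{x^0} \|_\square$. In view of Lemma~3.3, it suffices to show that $\| F_{x^0} \|_\square$ is negligible.

We have
\begin{equation*}
   \| F_{x^0} \|_\square^{2^m} = \Avg_{\underline{x}^1,\underline{x}^2} \Bigl| \Avg_{x_m} \prod_{\omega \in \{1,2\}^{m-1}} \mathcal{C}^{|\omega|} F_{x^0}(\underline{x}^\omega,x_m) \Bigr|^2 .
\end{equation*}
With a negligible error we may assume that $P_i^0$, $P_i^1$, $P_i^2$ are distinct for each $i < m$. We may also assume that all pairs $(\underline{x}^0,\underline{x}^\omega)$ are admissible, since otherwise the product is zero. Let $\Phi_\omega$ be the corresponding functions, and let $S''$ be the union of $\Sigma$ and these $3(m-1)$ places.

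Parametrize $x_m$ by its place $P$ and by the isomorphism $\iota = \iota_{x_m}$, and fix $\iota$. The product is then $F(\varphi_P)$, where
\begin{equation*}
   F = \xi \circ \iota \circ \sum_\omega (-1)^{|\omega|} \Phi_\omega
\end{equation*}
is a function on $\Gal(k(S'')/k)$. Let $\kappa$ be the commutator attached to $(\underline{x}^0,\underline{x}^1)$. By Proposition~4.3(ii), left translation by $\kappa$ adds $\beta$ to $\Phi_{(1,\dots,1)}$. By Proposition~4.3(iii), it fixes all the other $\Phi_\omega$. So it multiplies $F$ by a non-trivial $\ell$-th root of unity. Lemma~2.3 now shows that the average of $F(\varphi_P)$ is negligible. \qed

\medskip

A \emph{type} is an element $\tau \in \overline{T}{}^2 \times (\overline{T}{}^*)^2$. A pair $(\alpha,\alpha^*)$ has type $(\delta \alpha, \delta' \alpha, \delta \alpha^*, \delta' \alpha^*)$. By \eqref{beta}, the value $\beta(\alpha,\alpha^*)$ depends only on the type and on the parity of $m$. We denote it by $\beta_m(\tau)$.

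Let $\Ev_m$ be the set of $x$ at which there are a solution and a dual solution of level $m$ forming a pair of type $\tau$. Let $\Ev_m^+ \subset \Ev_m$ be the set of $x$ at which there is such a pair in which both members lift.

\subsection{Corollary} \emph{If $\beta_m(\tau) \neq 0$, then $\mathbb{P}(\Ev_m^+) \leq \ell^{-1} \mathbb{P}(\Ev_m)$, up to a negligible error.}

\medskip

\noindent\emph{Proof.} The set $\Ev_m$ is a union of cells. Let $Y$ be one of them. Let $\mathcal{D} \subset \mathcal{B}_Y$ be the set of forms $B$ for which some pair $(\alpha,\alpha^*)$ of type $\tau$ satisfies $B(\alpha,\cdot) = 0$ and $B(\cdot,\alpha^*) = 0$. By Lemma~4.2, $B_x \in \mathcal{D}$ for $x \in Y \cap \Ev_m^+$.

Suppose that $B$ and $B + j\beta$ both lie in $\mathcal{D}$, with $j \in \mathbb{F}_\ell$. Take $\alpha$ from a pair for $B$, and $\alpha^*$ from a pair for $B + j\beta$. Then $(\alpha,\alpha^*)$ again has type $\tau$, and both forms vanish on it. So $j \beta_m(\tau) = 0$, and $j = 0$. Thus the $\ell$ sets $\mathcal{D} + j\beta$ are disjoint.

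By Proposition~5.1 and Fourier inversion on $\mathcal{B}_Y$, the probability that $x \in Y$ and $B_x \in \mathcal{D} + j\beta$ is independent of $j$, up to a negligible error. Hence $\mathbb{P}(Y \cap \Ev_m^+) \leq \ell^{-1} \mathbb{P}(Y)$, up to a negligible error. Now sum over the cells, whose number is moderate. \qed

\section{Density of the exceptional characters}

We return to a full grid $A_1 \times \cdots \times A_N$, with $N$ large. In this section $C$ denotes constants independent of $N$, of $c$ and of the grid.

\subsection{Choice of the lattice} Suppose that $\chi_x$ is exceptional. Choose cocycles $w$ and $w^*$ representing non-zero classes in \eqref{exceptional}. By Lemma~1.3, for each $v \in S(\chi_x)$ there is a unique $t_v \in V$ with $w = \partial t_v$ on $\Gamma_v$. Write $t_i$ for $t_{P_i}$. Let $\Gamma$ act on $V \otimes \chi_x$ by the affine maps
\begin{equation*}
   g \star t = gt - w(g).
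\end{equation*}
For a non-empty $J \subset \{1,\dots,N\}$, let $T(J)$ be the $\OO$-module spanned by the differences $g \star t_i - g' \star t_j$, with $i,j \in J$ and $g,g' \in \Gamma$. If $\# J \geq 2$, the differences with $i \neq j$ suffice. The module $T(J)$ is bounded and $\Gamma$-stable. It is non-zero because $w$ is not a coboundary. Since $V$ is irreducible, it is a lattice.

If $\gamma \in I_{P_j}$ acts as $\zeta$, then $\gamma \star t_i - t_i = \lambda(t_i - t_j)$. Together with the identity $g \star t_j - g \star t_i = g(t_j - t_i)$, this gives
\begin{equation*}
   \lambda \, T(\{1,\dots,N\}) \subset T(J) \subset T(\{1,\dots,N\}).
\end{equation*}
Define $t_v^*$ and lattices $T'(J) \subset V^*$ from $w^*$ in the same way.

Start with $J = \{1,\dots,N\}$, and remove two indices whenever doing so makes $T'(J)$ smaller. By the inclusions above, this stops after a bounded number of steps. We obtain a set $J$ with $\# J \geq N - C$ such that removing any two further indices leaves $T'(J)$ unchanged.

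Rescale $w$ so that $T = T(J)$ belongs to a fixed finite set of representatives for the homothety classes of stable lattices. Rescale $w^*$ so that $T'(J)$ is contained in $T^*$ but not in $\varpi T^*$. Then some generator of $T(J)$, involving indices $i_1 \neq i_2$, pairs non-trivially modulo $\varpi$ with $T'(J) = T'(J - \{i_1,i_2\})$. So there are four distinct indices $i_1,\dots,i_4 \in J$ and elements $g_1,\dots,g_4 \in \Gamma$ with
\begin{equation} \label{unit}
   \langle g_2 \star t_{i_2} - g_1 \star t_{i_1}, \ g_4 \star t_{i_4}^* - g_3 \star t_{i_3}^* \rangle \not\equiv 0 \pmod \varpi .
\end{equation}

Subtract coboundaries from $w$ and $w^*$ so that $t_{i_1} = 0$ and $t_{i_1}^* = 0$. This does not change the differences above. Now $w$ takes values in $T$, and $t_i \in T$ for $i \in J$. By Lemma~1.3, $t_v \in \lambda^{-b}T$ for all $v \in S(\chi_x)$. The same statements hold for $w^*$ and $T^*$.

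Condition \eqref{unit} depends only on the images of the $g_j$ in the affine groups of $T/\varpi T$ and $T^*/\varpi T^*$. So it holds on a subset of $\Gamma^4$ of Haar measure at least $1/C$. For a quadruple in this subset, number the factors of the grid so that $i_j = j$ and so that $J$ is an initial segment. Let $\tau$ be the type of the reduction of $(w,w^*)$. By \eqref{beta}, the two values of $\beta_m(\tau)$, for $m$ even and $m$ odd, differ by twice the left side of \eqref{unit}. Since $\ell$ is odd, at least one of them is non-zero.

\subsection{Theorem} \emph{If $V$ is irreducible and locally acyclic, the exceptional characters have density zero in $\X$.}

\medskip

\noindent\emph{Proof.} Consider a grid in which a proportion $\eta$ of the points are exceptional. For each exceptional point make the choices of \S~6.1. There are at most $C N^C$ possibilities for $(T,J,i_1,\dots,i_4)$, and at most $C$ types. We fix the most frequent of these tuples, average over $(g_1,\dots,g_4) \in \Gamma^4$, and then fix the most frequent type. This gives a single system $(T,J,i_j,g_j,\tau)$ that serves for a set $\Ev$ of points with $\mathbb{P}(\Ev) \geq \eta/(C N^C)$. Here $\mathbb{P}$ is the uniform probability on the full grid. We number its factors as in \S~6.1.

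For $5 \leq m \leq \# J$, define subsets $\Ev_m$ and $\Ev_m^+$ of the full grid by applying the definitions of \S~5 for each value of $(x_i)_{i > m}$. Reducing $w$ and $w^*$ modulo $\lambda^m$ shows that $\Ev \subset \Ev_m$.

Let $m' = m + 2b + 2 \leq \# J$. By \eqref{almost}, a solution of level $m'$ satisfies $w \equiv \partial t_i$ modulo $\lambda^{m+b+1}$ on all of $\Gamma_{P_i}$, for every $i \leq m'$. So it reduces to a solution of level $m$ that lifts. The same holds for dual solutions, and reduction preserves the type. Hence $\Ev_{m'} \subset \Ev_m^+$.

If $m$ has a parity for which $\beta_m(\tau) \neq 0$, Corollary~5.2 now gives
\begin{equation*}
   \mathbb{P}(\Ev_{m+2b+2}) \leq \ell^{-1} \, \mathbb{P}(\Ev_m) + o(1) \qquad (c \to \infty).
\end{equation*}
Start from $m = 5$ or $m = 6$ and iterate. Since $\# J \geq N - C$, we obtain
\begin{equation*}
   \eta \leq C N^C \ell^{-N/(2b+2)} + o(1),
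\end{equation*}
uniformly in the grid. By Lemma~2.2, the upper density of the exceptional characters is $O(N^C \ell^{-N/(2b+2)})$. Let $N \to \infty$. \qed

\section{Automorphic $L$-functions}

\subsection{Twists and Galois representations} The group ${\bf M}$ is one of
\begin{equation*}
   {\rm GL}_n, \qquad {\rm GL}_{n_1} \times {\rm GL}_{n_2}, \qquad {\rm Res}_{K/k} {\rm GL}_n, \qquad {\rm Res}_{K/k} {\rm GL}_n \times {\rm U}_1,
\end{equation*}
where $K/k$ is a separable quadratic extension. Let $\det \colon {\bf M} \to {\rm GL}_1$ be the determinant of the first factor, composed with the norm in the last two cases. For $\chi \in \X$, put $\pi_\chi = \pi \otimes (\chi \circ \det)$.

Let $\pi$ be unitary and cuspidal. Twisting its general linear factors by imaginary powers of the absolute value of the determinant only translates $s$ vertically. So we may assume that their central characters have finite order. By \cite[Th\'eor\`emes VI.9, VI.10 and \S~VII.1]{laf}, they are tempered at every place. They correspond to irreducible $\ell$-adic representations that are pure of weight $0$, compatibly with the local Langlands correspondence.

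Let $\rho_i$ be the semisimple representation of $\Gamma$ obtained by applying $r_i$ to these. It is a standard representation, a tensor product, an exterior or symmetric square, or an induction or tensor induction from $K$, possibly twisted by a character of finite order. The local factors of the Langlands-Shahidi method agree with the Galois factors; see \cite{hl11,hl13} and \cite[\S\S~6--7]{lom}. Therefore
\begin{equation} \label{compare}
   L(s,\pi_\chi,r_i) = L(q^{-s}, \rho_i \otimes \chi^{e_i}).
\end{equation}
Here $e_i = 2$ for the exterior square, symmetric square and Asai $L$-functions, and $e_i = 1$ in the other cases.

\subsection{Theorem} \emph{Let $\rho$ be a semisimple representation of $\Gamma$ over $\Qlb$, and let $Z_0 \in \Qlb^\times$. Then $L(Z,\rho \otimes \chi)$ is a polynomial for all but finitely many $\chi \in \X$. It is non-zero at $Z_0$ for a set of $\chi$ of density one.}

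\medskip

\noindent\emph{Proof.} The $L$-function is multiplicative in $\rho$, so we may assume that $\rho$ is irreducible. Only finitely many $\chi \in \X$ are unramified wherever $\rho$ is. For the others, apply Lemma~1.2 and Theorem~6.2. \qed

\medskip

\noindent{\bf Remark.} By Lemma~2.1, every coset of a subgroup of finite index in $\X$ has positive lower density. So the theorem remains true if one prescribes $\chi$ at finitely many places, as long as some character meets the conditions. For $k = \mathbb{F}_q(t)$, this covers the family of Dirichlet characters.

\subsection{Theorem} \emph{Let $k$ be a global function field with field of constants $\mathbb{F}_q$, and let $\ell^a$ be a power of an odd prime not dividing $q$. Let ${\bf M}$ be as in \S~7.1, and let $\pi$ be a unitary cuspidal automorphic representation of ${\bf M}(\mathbb{A}_k)$. For each $i$, the $L$-functions $L(s,\pi_\chi,r_i)$, $\chi \in \X$, have the following properties.}
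\begin{itemize}
   \item[(i)] (Rationality) \emph{They are rational in $q^{-s}$, and all but finitely many are polynomials.}
   \item[(ii)] (Functional equation) $L(s,\pi_\chi,r_i) = \varepsilon(s,\pi_\chi,r_i) L(1-s,\tilde{\pi}_\chi,r_i)$.
   \item[(iii)] (Riemann hypothesis) \emph{Their zeros lie on the line $\Re(s) = 1/2$.}
   \item[(iv)] (Non-vanishing) \emph{For every $s_0 \in \mathbb{C}$, the set of $\chi$ with $L(s_0,\pi_\chi,r_i) \neq 0$ has density one in $\X$.}
\end{itemize}

\medskip

\noindent\emph{Proof.} Rationality and (ii) are \cite[Theorem~7.7]{lom}, applied to $\pi_\chi$. Part (iii) follows from \eqref{compare} and \cite[3.2.3]{del}. Since $\ell$ is odd, $\chi \mapsto \chi^{e_i}$ is a bijection of $\X$ that preserves conductors. So the rest of (i), and (iv), follow from \eqref{compare} and Theorem~7.2 with $Z_0 = q^{-s_0}$. \qed

\end{document}
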